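\documentclass[a4paper, 11pt, reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exas}[thm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Int}{Int}
\newcommand{\V}{\mathcal{V}}
\newcommand{\bV}{\overline{\mathcal{V}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title{Realizing monoids with graded refinement by exchange rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a realization theorem for exchange rings which assumes no cancellation or comparability. A commutative monoid $M$ has graded refinement if homomorphisms into $M$ extend from the degree zero part of any standard $\mathbb{Z}$-graded monoid; Riesz refinement is a special case of this condition. We show that every countable conical monoid with an order-unit and graded refinement is isomorphic to the monoid of finitely generated projective modules over a semiprimitive exchange ring. This applies to monoids of intervals in Riesz groups and to algebraically closed conical monoids, which need not be separative. It follows that the Realization Problem for exchange rings has a positive answer for a dense $G_\delta$ set of countable conical refinement monoids.
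\end{abstract}

\maketitle

\section{Introduction}
Much of the structure of a ring $R$ is recorded by the monoid $\V(R)$ of isomorphism classes of its finitely generated projective modules. For algebras built from graphs this monoid can be read off from the graph. Ara, Moreno and Pardo \cite{amp} computed it for Leavitt path algebras and found that it has the refinement property, as it does for von Neumann regular rings. Such algebras are seldom regular, but they are close to being so. For example, Hazrat and Nam \cite{hn} used Steinberg algebras to prove that the Leavitt path algebra of an ultragraph without sinks is graded regular and semiprimitive.

One of the main motivations for the subject is the Realization Problem. It asks whether every countable conical refinement monoid is $\V(R)$ for a regular ring $R$, or at least for an exchange ring (see \cite{ara} and \cite{ag}). Ara and Brustenga \cite{ab} realized graph monoids, and Ara, Bosa and Pardo \cite{abp} realized all finitely generated conical refinement monoids; see \cite{abcpv} for recent work in this direction. Ara and Goodearl \cite{ag} realized two particular wild monoids. The monoids realized in the literature are all separative, that is, $2x=x+y=2y$ implies $x=y$, and it was asked in \cite{agop} whether $\V(R)$ is separative for every exchange ring (see also \cite{levels}). By contrast, Wehrung \cite{weh} showed that every conical monoid embeds in a conical refinement monoid. A positive solution of the problem must therefore realize prescribed monoids in which cancellation fails badly.

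In this article we give a realization theorem of this kind. The refinement property says that homomorphisms extend from the degree zero part of the free commutative monoid on generators of degrees $1,1,-1,-1$. We ask for the same extension property for all finitely generated $\mathbb{Z}$-graded monoids with generators of degrees $0$ and $\pm1$, both signs occurring, and call it \emph{graded refinement}. We prove that every countable conical monoid with an order-unit and graded refinement is isomorphic to $\V(R)$ for a semiprimitive exchange algebra $R$ over any given finite field (Theorem~\ref{main}). We use this to realize monoids of intervals in arbitrary countable Riesz groups (Theorem~\ref{intervals}), some of which are not separative, and all countable algebraically closed conical monoids. In particular, the generic countable conical refinement monoid is realized by an exchange ring (Theorem~\ref{generic}). We do not solve the full problem: graded refinement is strictly stronger than refinement (Example~\ref{limit}), and we do not claim that our rings are regular.

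The rings are built from Bergman's universal constructions \cite{berg} and one further construction, which adjoins a universal exchange idempotent. The main point is that, up to homotopy of projective modules, this last step is controlled by a $\mathbb{Z}$-graded monoid whose degree zero part is the old monoid (Proposition~\ref{key}). We rely on ideas of Schofield \cite{sch}. Lemma~\ref{lattices}, the treatment of bound modules in Proposition~\ref{finite} and the description of projective modules by filtered lattices follow his work, and we include proofs for our setting. The modifications in Lemma~\ref{forms} are the usual elementary transformations of vector bundles.

\section{Preliminaries}
Monoids are commutative, rings are unital, and modules are right modules. We abbreviate ``finitely generated'' and ``finitely presented'' to f.g.\ and f.p.

\subsection{Monoids and exchange rings}
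In a monoid $M$ we write $x\le y$ if $y=x+z$ for some $z$. An element $u$ is an \emph{order-unit} if every element lies below a multiple of $u$. The monoid is \emph{conical} if $x+y=0$ implies $x=y=0$. A nonzero conical monoid is \emph{simple} if all its nonzero elements are order-units. It is a theorem of R\'edei that f.g.\ monoids are finitely presented.

A ring $R$ is an \emph{exchange ring} if for each $f\in R$ there is an idempotent $e\in fR$ with $1-e\in(1-f)R$. Quotients of exchange rings are exchange rings, and in a semiprimitive exchange ring each nonzero ideal contains a nonzero idempotent \cite{nich}. If $I$ is an ideal of an exchange ring $R$, then
\begin{equation}\label{quot}
\V(R/I)\cong\V(R)/\V(I)
\end{equation}
by \cite[Proposition 1.4]{agop}. Here $\V(I)$ consists of the classes of idempotent matrices over $I$, and $x,y$ are identified when $x+z=y+z'$ for some $z,z'\in\V(I)$.

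\subsection{Graded monoids}
A \emph{graded monoid} is a monoid $N$ with a homomorphism $\deg:N\to\mathbb{Z}$. We write $N_0=\deg^{-1}(0)$.

\begin{defn}
A graded monoid $N$ is \emph{standard} if it is generated by finitely many elements of degrees $0$, $1$ and $-1$, and both $1$ and $-1$ occur. A monoid $M$ has \emph{graded refinement} if, for every standard $N$, every homomorphism $N_0\to M$ extends to $N$.
\end{defn}

If $N$ is free on $h_1,h_2$ of degree $1$ and $g_1,g_2$ of degree $-1$, then $N_0$ is generated by the elements $p_{ij}=h_i+g_j$ subject only to $p_{11}+p_{22}=p_{12}+p_{21}$. For this $N$ the extension property is exactly the refinement property.

\begin{lem}\label{envelope}
Let $(p_{ij})_{i\in I,j\in J}$ be a nonempty family in a monoid $M$ such that
\begin{equation}\label{array}
p_{ij}+p_{i'j'}=p_{ij'}+p_{i'j}\quad\text{for all }i,i',j,j'.
\end{equation}
There is a graded monoid $M\langle p\rangle$ with degree zero part $M$, generated by $M$ and elements $h_i$, $g_j$ of degrees $1$, $-1$, such that:

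$(1)$ $h_i+g_j=p_{ij}$;

$(2)$ two elements of degree $n>0$ are equal if they become equal after adding $g_{j_1}+\dots+g_{j_n}$ for every choice of $j_1,\dots,j_n$, and likewise in negative degrees.
\end{lem}
\begin{proof}
Adjoin the $h_i$ and $g_j$ freely to $M$. For $x$ of degree zero, define $\varepsilon(x)\in M$ by pairing off the $h$'s and $g$'s in $x$ and replacing each $h_i+g_j$ by $p_{ij}$. By \eqref{array} this does not depend on the pairing, so $\varepsilon$ is additive. Declare $x\equiv y$ if $x,y$ have the same degree and $\varepsilon(x+z)=\varepsilon(y+z)$ for all $z$ of the opposite degree. This is a congruence, and the quotient has the stated properties.
\end{proof}

\subsection{Elementary algebras}
Let $R$ be an algebra over a field $k$. An \emph{elementary extension} $R'$ of $R$ is a $k$-algebra obtained by universally adjoining one of the following:
\begin{itemize}
\item[(I)] an idempotent endomorphism of a nonzero f.g.\ projective module $P$;
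\item[(II)] an isomorphism between nonzero f.g.\ projective modules $P$ and $Q$;
\item[(III)] for given $a,b\in R$ with $a+b=1$ and $ab\ne0$, elements $e,v_1,v_2$ with
\[e^2=e,\quad v_1=v_1e,\quad av_1=e,\quad v_2=v_2(1-e),\quad bv_2=1-e.\]
\end{itemize}
An algebra is \emph{elementary} if it is obtained from $k$ by finitely many such extensions. These constructions commute with extension of the ground field. By \cite[Theorems 5.1 and 5.2]{berg}, in case (I) the monoid $\V(R')$ is obtained from $\V(R)$ by adjoining two generators with sum $[P]$, and in case (II) by imposing $[P]=[Q]$.

\begin{lem}
Elementary algebras are left and right hereditary.
\end{lem}
\begin{proof}
An algebra is hereditary if homomorphisms from it lift along square-zero extensions \cite{cq}. So let $R\to A$ be given, let $I$ be an ideal of $A$ with $I^2=0$, and suppose that the new data are given over $A/I$. In cases (I) and (II) they clearly lift. In case (III), lift $e$ to an idempotent, and lift the $v_i$ so that $v_1=v_1e$ and $v_2=v_2(1-e)$. Then $w=av_1+bv_2\in1+I$ is invertible, and $wew^{-1}$, $v_1w^{-1}$, $v_2w^{-1}$ satisfy the relations.
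\end{proof}

Over a hereditary ring, f.g.\ submodules of f.p.\ modules are f.p. A module is \emph{bound} if it has no nonzero homomorphism to a projective module. Every f.p.\ module over a left and right hereditary ring is the direct sum of a bound module and a projective module.

\subsection{Homotopy of projective modules}
Let $R$ be elementary, let $K=k(t)$, and let $\cO\subseteq K$ be the ring of functions with no pole at $0$ or $1$. Subscripts $\cO$ and $K$ denote extension of scalars. The \emph{fibres} of an $R_\cO$-module $E$ are $E_0=E/tE$ and $E_1=E/(t-1)E$. Let $\bV(R)$ be the quotient of $\V(R)$ by the relations $[E_0]=[E_1]$, where $E$ is f.g.\ projective. A homomorphism on $\V(R)$ is \emph{homotopy invariant} if it factors through $\bV(R)$.

\begin{lem}\label{pencil}
Let $\pi_0,\pi_1:P\to T$ be maps from an f.g.\ projective $R$-module to an f.p.\ module. If $(1-t)\pi_0+t\pi_1:P_\cO\to T_\cO$ is onto, then $[\ker\pi_0]=[\ker\pi_1]$ in $\bV(R)$. This happens in each of the following cases:

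$(1)$ there are $\xi_i\in P$ such that the $\pi_0(\xi_i)$ generate $T$ and $\pi_1(\xi_i)\in k^\times\pi_0(\xi_i)$;

$(2)$ $\pi_0(\ker\pi_1)=\pi_1(\ker\pi_0)=T$.
\end{lem}
\begin{proof}
The kernel of $(1-t)\pi_0+t\pi_1$ is f.g.\ projective by Schanuel's lemma. Its fibres are the $\ker\pi_i$, since $T_\cO$ is flat over $\cO$. For (1), note that $1-t+t\lambda$ is a unit of $\cO$ for $\lambda\in k^\times$. In (2) the image contains $(1-t)T_\cO$ and $tT_\cO$.
\end{proof}

A \emph{form} of an $R_K$-module $X$ is an f.g.\ projective $R_\cO$-submodule $E$ with $E_K=X$.

\begin{lem}\label{forms}
Let $X$ be an f.g.\ projective $R_K$-module.

$(1)$ $X$ has a form.

$(2)$ Let $E$ be a form of $X$, let $P,B$ be f.g.\ projective over $R_\cO$, and let $x:P_K\to X$ and $y:X\to B_K$ satisfy $yx(P)\subseteq B$. Then $X$ has a form $E'$ with $E'_i\cong E_i$ for $i=0,1$, $x(P)\subseteq E'$ and $y(E')\subseteq B$.

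$(3)$ Any two forms of $X$ have isomorphic fibres.
\end{lem}
\begin{proof}
Let $q:E\to B$ be a map of f.g.\ projective $R_\cO$-modules, let $\pi\in\{t,t-1\}$, and put $E'=q^{-1}(\pi B)$. Then $E/E'$ embeds in $B/\pi B$, so it is f.g.\ projective over $R$. Hence $E'$ is f.g.\ projective over $R_\cO$. Both $E/\pi E$ and $E'/\pi E'$ are isomorphic to $E/E'\oplus E'/\pi E$, and the other fibre is unchanged. We call $E'$ the modification of $E$ along $q$ at $\pi$.

(1) Write $X=p(E_K)$ with $E$ free and $p$ idempotent. Choose $0\neq c\in\cO$ with $cp(E)\subseteq E$. If $\pi$ divides $c$, modify $E$ along $q=cp$ at $\pi$. As $q^2=cq$, the new module is stable under $(c/\pi)p$. After finitely many steps we reach a module stable under $p$, and its image under $p$ is a form of $X$.

(2) After scaling $E$ we have $x(P)\subseteq E$. Choose $0\ne c\in\cO$ with $cy(E)\subseteq B$. If $\pi$ divides $c$, the modification along $cy$ at $\pi$ still contains $x(P)$, and $(c/\pi)y$ maps it into $B$. Now repeat.

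(3) Apply (2) with $P=B$ the second form and $x=y=1$.
\end{proof}

Part (3) gives a criterion for a homomorphism $\delta$ on $\V(R)$ to be homotopy invariant:
\begin{itemize}
\item[$(*)$] it suffices that $\V(R_K)$ be generated by modules having a form $E$ with $\delta[E_0]=\delta[E_1]$.
\end{itemize}

\section{Projective modules over elementary algebras}
In this section we prove a finiteness property of elementary algebras (Proposition~\ref{finite}), analyse extensions of type (III) (Proposition~\ref{key}), and deduce the realization theorem (Theorem~\ref{main}). Throughout, $R$ is an elementary $k$-algebra and $R'$ is an elementary extension of $R$.

Given f.g.\ projective $R$-modules $P_1,\dots,P_m$, form the left and right hereditary algebra
\[\Lambda=\begin{pmatrix}R&\bigoplus_i\Hom(P_i,R)\\0&k^m\end{pmatrix}.\]
A $\Lambda$-module is a tuple $F=(X,U_1,\dots,U_m)$, where $X$ is an $R$-module and the $U_i$ are vector spaces with linear maps $\mu_i:\Hom(P_i,X)\to U_i$. Let $\widehat X$ be the module in which every $\mu_i$ is the identity. Let $D_i$ be the module with $U_i=k$ and all other entries zero. The f.g.\ projective $\Lambda$-modules are the finite direct sums of the $D_i$ and of modules $\widehat X$ with $X$ f.g.\ projective. By the snake lemma, $\ker\mu_i$ and $\coker\mu_i$ are finite-dimensional when $F$ is f.p.

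We choose the $P_i$, and a set $\cS$ of f.p.\ $\Lambda$-modules, according to the type of $R'$:
\begin{itemize}
\item[(I)] $P_1=P_2=P$, and $\cS$ consists of $(P,\End(P)/k,\End(P)/k)$;
\item[(II)] $P_1=P\oplus Q$, and $\cS$ consists of the two modules $(B,\Hom(P_1,B)/k\,\mathrm{pr}_B)$, where $B$ is the first or second summand;
\item[(III)] $P_1=P_2=R$, and $\cS$ consists of $S=(R,R/ka,R/kb)$.
\end{itemize}
Call $F$ \emph{perpendicular} if $\Hom(-,F)$ and $\Ext^1(-,F)$ vanish on $\cS$. In case (I) this says that $(\mu_1,\mu_2):\Hom(P,X)\to U_1\oplus U_2$ is bijective. In case (II) it says that $\mu_1$ is bijective on each of $\Hom(P,X)$ and $\Hom(Q,X)$. In case (III) it says that $x\mapsto(\mu_1(xa),\mu_2(xb))$ is a bijection $X\to U_1\oplus U_2$. In each case this structure is precisely an action of $R'$ on $X$; in case (III), $U_1=Xe$, $U_2=X(1-e)$ and $\mu_i(x)=xv_i$. We therefore identify $R'$-modules with perpendicular $\Lambda$-modules. This inclusion is exact and has a left adjoint $L$, given by universal localization. We have $L\widehat X=X\otimes_RR'$, and $L$ preserves f.g.\ projectives.

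The members of $\cS$ are bound, have endomorphism ring $k$, and admit no nonzero maps to one another. This is immediate except for $\End(S)$ in case (III). There an endomorphism is an element $r\in R$ with $ra=\lambda a$ and $rb=\lambda'b$ for some scalars $\lambda,\lambda'$. Then $r=\lambda a+\lambda'b$, so $(\lambda'-\lambda)ba=0$ and $r=\lambda$.

Let $\cE$ be the class of modules having a finite filtration with factors in $\cS$. By induction on length, kernels, images and cokernels of maps in $\cE$ lie in $\cE$. A \emph{lattice} in an $R'$-module $Y$ is an f.p.\ $\Lambda$-submodule $F$ such that each finite subset of $Y/F$ lies in a submodule belonging to $\cE$. Maps from $F$ to perpendicular modules then extend uniquely to $Y$, so $Y=LF$.

\begin{lem}[{cf.\ \cite[Theorems 2.6 and 2.7]{sch}}]\label{lattices}
$(1)$ If $F$ is f.p.\ and receives no nonzero map from a member of $\cS$, then $F$ embeds in $LF$ as a lattice.

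$(2)$ Any two lattices $F,F'$ in $Y$ lie in a lattice $F''$ with $F''/F,\,F''/F'\in\cE$.

$(3)$ Every f.g.\ projective $R'$-module has a lattice which embeds in a module $F_2\supseteq\widehat R^n$ with $F_2/\widehat R^n\in\cE$.
\end{lem}
\begin{proof}
(1) Put $F_0=F$. Let $F_{n+1}$ be the extension of a direct sum of members of $\cS$ by $F_n$ whose components form a basis of $\Ext^1(S',F_n)$ for each $S'\in\cS$. The connecting maps are then bijective. So $\Hom(S',F_{n+1})=0$, and $\Ext^1(S',F_n)$ maps to zero in $\Ext^1(S',F_{n+1})$. Thus $\bigcup F_n$ is perpendicular. Maps from $F$ to perpendicular modules extend uniquely to it, so it is $LF$. The lattice condition follows by induction on $n$, because $\Ext^1(S',-)$ commutes with directed unions.

(2) Choose $F+F'\subseteq F''\subseteq F_3\subseteq F_4$ with $F''/F$, $F_3/F'$ and $F_4/F$ in $\cE$. Then $F_4/F''\in\cE$, and $F''/F'$ is the kernel of $F_3/F'\to F_4/F''$.

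(3) Let $E=p(R'^n)$ with $p$ idempotent. By (1), $F_0=\widehat R^n$ is a lattice in $R'^n$. Choose $F_1\supseteq F_0+pF_0$ and $F_2\supseteq F_1+pF_1$ with $F_i/F_0\in\cE$. If $C$ is the cokernel of $1-p:F_0\to F_1$, then $p$ induces $LC\cong E$. Since $C\to E$ factors through the surjection $C\to pF_1$, we get $L(pF_1)\cong E$. By (1), $pF_1$ is a lattice in $E$.
\end{proof}

The next result is the only place where the size of the field matters.

\begin{prop}\label{finite}
If $k$ is finite, then each f.p.\ module over an elementary $k$-algebra has only finitely many f.g.\ bound submodules.
\end{prop}
\begin{proof}
This holds for $k$. We assume it for $R$, and prove it for $\Lambda$ and then for $R'$.

Let $F'=(X',U'_1,\dots,U'_m)$ be an f.g.\ bound submodule of an f.p.\ $\Lambda$-module $F=(X,U_1,\dots,U_m)$. Then $U'_i=\mu_i\Hom(P_i,X')$, since otherwise $F'$ maps onto $D_i$. Let $X_0$ be the sum of the images of all maps in the sets $\Hom(P_i,X')\cap\ker\mu_i$. These are subsets of fixed finite sets, so there are finitely many possibilities for $X_0$. Any map $X'/X_0\to R$ induces a map $F'\to\widehat R$. Hence $X'/X_0$ is a bound submodule of the f.p.\ module $X/X_0$. This leaves finitely many possibilities for $F'$.

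Now let $Y$ be an f.p.\ $R'$-module. Restricting a presentation to suitable lattices gives $Y=LC$ with $C$ f.p. Let $C'$ be maximal among the f.g.\ bound submodules of $C$ with $LC'=0$. By maximality, $F=C/C'$ receives no nonzero map from a member of $\cS$, so it is a lattice in $Y$.

Let $Y'\subseteq Y$ be f.g.\ and bound. It also has a lattice $F'$. The module $T=F'/(F\cap F')$ embeds in a member of $\cE$. As $\Lambda$ is hereditary, $\Ext^1(T,-)$ vanishes on perpendicular modules. It follows that $LT$ is projective and that $Y'\cong L(F\cap F')\oplus LT$. Write $F\cap F'=B\oplus W$ with $B$ bound and $W$ projective. Since $Y'$ is bound, $LT=LW=0$. Thus $Y'$ is generated by $B$, which is one of the finitely many f.g.\ bound submodules of $F$.
\end{proof}

Until Theorem~\ref{main}, the field $k$ is arbitrary and $R'$ has type (III). Let $\mathcal X$ and $\mathcal Z$ be the sets of f.g.\ right ideals of $R$ containing $a$ and $b$, respectively. For $X\in\mathcal X$ and $Z\in\mathcal Z$ we have $X+Z=R$, so $X\cap Z$ is f.g.\ projective. Put $p_{XZ}=[X\cap Z]\in\bV(R)$.

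This family satisfies \eqref{array}. Indeed, define $\pi_0,\pi_1:X\oplus X'\to R/Z\oplus R/Z'$ by $\pi_0(x,x')=(\bar x,\bar x')$ and $\pi_1(x,x')=(\bar x',\bar x)$. The map $(1-t)\pi_0+t\pi_1$ sends $(a,0)$ and $(0,a)$ to $(1-t,t)$ and $(t,1-t)$. Since $1-2t$ is a unit of $\cO$, it is onto, and Lemma~\ref{pencil} applies. We can therefore form the graded monoid
\[N=\bV(R)\langle p\rangle,\]
with generators $h_X$ and $g_Z$. Note that $h_X+g_R=[X]$ and $h_R+g_Z=[Z]$.

Call a $\Lambda$-module \emph{basic} if it is f.g.\ projective, or is given as an f.g.\ submodule of $S$. Submodules of a basic module are regarded as being of the same kind. Let $X$ be the first entry of a basic module $F$. Its set $m$ of \emph{marks} is $\varnothing$ in the first case and $X\cap\{a,b\}$ in the second. Then
\[F\cong F(X,m)\oplus D_1^c\oplus D_2^d,\]
where $F(X,m)$ is obtained from $\widehat X$ by replacing $U_1$ with $X/ka$ if $a\in m$, and $U_2$ with $X/kb$ if $b\in m$. Both marks occur only for $F=S$. Define
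\[\omega(F)=\omega(X,m)+c\,g_R+d\,h_R\in N,\]
where $\omega(X,m)$ is $[X]$, $h_X$, $g_X$ or $0$ according as $m$ is $\varnothing$, $\{a\}$, $\{b\}$ or $\{a,b\}$.

The following version of Schanuel's lemma is the main calculation.

\begin{lem}\label{schanuel}
Let $A'\subseteq A$ and $C'\subseteq C$ be basic modules with $A/A'\cong C/C'$. Then
\[\omega(A)+\omega(C')=\omega(A')+\omega(C).\]
\end{lem}
\begin{proof}
Let $X'\subseteq X$ and $Y'\subseteq Y$ be the first entries, and let $\theta:X/X'\to Y/Y'$ be the induced isomorphism. If $A'=S$ or $C'=S$, both quotients vanish and there is nothing to prove. So assume that $X'$ and $Y'$ have at most one mark each.

The index $\iota=\dim\ker\mu_1-\dim\coker\mu_1$ is additive on exact sequences. So the number of marks $a$, minus the number of summands $D_1$, has the same value $n\le2$ on both sides. Adding $g_R$ to $\omega(X,m)$ erases a mark $a$. Use the terms $g_R$ coming from the summands $D_1$ to erase as many marks $a$ as possible. Equally many terms $g_R$ remain on the two sides, and it suffices to prove the equation without them.

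If $n\le0$, no mark $a$ remains. If $n=2$, all four modules keep it. If $n=1$, we can arrange that it remains exactly at $X,X'$, or exactly at $Y,Y'$, unless neither $X'$ nor $Y'$ had it. In that case it remains at $X,Y$, and we call $a$ \emph{crossed}. We then have $\iota(A')=\iota(C')=0$, so $\mu_1$ is bijective for $A'$ and $C'$. Hence $\bar a$ spans $\ker\mu_1$ in both quotients, and $\theta(\bar a)\in k^\times\bar a$.

Do the same for $b$. Up to interchanging $a$ with $b$, and $A$ with $C$, eight cases remain. We test equalities in positive degree by Lemma~\ref{envelope}(2). Note that for $X'\subseteq X$ in $\mathcal X$ and $Z\in\mathcal Z$ we have $(X\cap Z)/(X'\cap Z)\cong X/X'$.

\emph{Case 1: no marks.} The equation $[X]+[Y']=[X']+[Y]$ is Schanuel's lemma.

\emph{Case 2: only $a$, at $X,X'$.} Adding $g_Z$ gives $[X\cap Z]+[Y']=[X'\cap Z]+[Y]$, which holds by Schanuel's lemma.

\emph{Case 3: only $a$, at all four modules.} Adding $g_Z+g_{Z'}$ gives
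\[[X\cap Z]+[Y'\cap Z']=[X'\cap Z]+[Y\cap Z'],\]
which holds for the same reason.

\emph{Case 4: only $a$, crossed.} We need $[X\cap Z]+[Y']=[X']+[Y\cap Z]$. The module $E=\{(x,y)\in X\oplus Y\mid\theta(\bar x)=\bar y\}$ is f.g.\ projective and contains $\xi=(a,\lambda a)$ for some $\lambda\in k^\times$. The two projections induce maps $E\to R/Z$ with kernels isomorphic to $(X\cap Z)\oplus Y'$ and $X'\oplus(Y\cap Z)$. As $\bar a$ generates $R/Z$, Lemma~\ref{pencil}(1) applies.

\emph{Case 5: $a$ at $X,X'$ and $b$ at $Y,Y'$.} We need $[X\cap Y']=[X'\cap Y]$. These modules are the kernels of the natural maps from $X\cap Y$ to $Y/Y'$ and to $X/X'\cong Y/Y'$. Lemma~\ref{pencil}(2) applies.

\emph{Case 6: $a$ at $X,X'$ and $b$ crossed.} Here $X=R$, and we need $[Y']=[X'\cap Y]$. These modules are the kernels of two maps $Y\to R/X'$, one induced by $\theta^{-1}$ and one by inclusion. Apply Lemma~\ref{pencil}(1) with $\xi=b$.

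\emph{Case 7: $a$ at all four modules and $b$ crossed.} Here $X=Y=R$, and we need $h_{Y'}=h_{X'}$. Since $\bar b=\bar1$ in both quotients, $\theta(\bar1)\in k^\times\bar1$. So $X'=Y'$.

\emph{Case 8: both crossed.} Here $X=Y=R$, and we need $[Y']=[X']$. Apply Lemma~\ref{pencil}(1) to the two surjections $R\to R/X'$, with $\xi_1=a$ and $\xi_2=b$.
\end{proof}

Call an f.p.\ $\Lambda$-module \emph{filtered} if it has a finite filtration with basic factors. An f.g.\ submodule of a filtered module is filtered by intersection.

\begin{lem}\label{JH}
The sum $\omega(F)$ of the values of $\omega$ on the factors of a filtered module $F$ depends only on the isomorphism class of $F$. It is additive on short exact sequences of filtered modules.
\end{lem}
\begin{proof}
Fix a filtration $(F_i)$, and a map $\phi$ from $F$ onto a basic module. Put $F'_i=F_i\cap\ker\phi$, and compute $\omega(F_i)$ and $\omega(F'_i)$ from these filtrations. The cokernel of $F'_{i+1}/F'_i\subseteq F_{i+1}/F_i$ is $\phi F_{i+1}/\phi F_i$. By Lemma~\ref{schanuel},
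\[\omega(F_{i+1}/F_i)+\omega(\phi F_i)=\omega(F'_{i+1}/F'_i)+\omega(\phi F_{i+1}).\]
Induction on $i$ gives $\omega(F_i)=\omega(F'_i)+\omega(\phi F_i)$; no cancellation is needed. Given a second filtration, take $\phi$ to be the map onto its top factor and use induction on its length. Additivity follows by concatenating filtrations.
\end{proof}

For $X\in\mathcal X$, consider the map $eR'\to X\otimes R'$ with $e\mapsto a\otimes v_1$. It is split injective, since its composite with $X\otimes R'\to R'$ is the inclusion. Its cokernel $H_X=LF(X,\{a\})$ is therefore projective. Define $G_Z=LF(Z,\{b\})$ in the same way. We have $LD_1\cong G_R$, $LD_2\cong H_R$ and $LS=0$.

\begin{prop}\label{key}
Let $R'$ be an extension of type $\mathrm{(III)}$ of an elementary algebra $R$.

$(1)$ $\V(R')$ is generated by the image of $\V(R)$ and the classes $[H_X]$ and $[G_Z]$.

$(2)$ There is a homotopy invariant homomorphism $\omega:\V(R')\to N$ with $\omega[W\otimes R']=[W]$ for $[W]\in\V(R)$, $\omega[H_X]=h_X$ and $\omega[G_Z]=g_Z$.

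$(3)$ If $k$ is finite and $\V(R)$ is f.g., then $\V(R')$ is f.g.\ and $N$ is standard.
\end{prop}
\begin{proof}
(1) By Lemma~\ref{lattices}(3), each f.g.\ projective $R'$-module $E$ has a filtered lattice $F$. Each basic module is the cokernel of an injective map of projectives which $L$ makes split injective. Thus the first derived functor of $L$ vanishes on basic modules, and $L$ sends them to projectives. Hence $E=LF$ is the direct sum of the images under $L$ of the factors of $F$.

(2) Put $\omega[E]=\omega(F)$. Since $\omega$ vanishes on $\cE$, Lemmas~\ref{lattices}(2) and \ref{JH} show that this does not depend on $F$. It is clearly additive. Projective modules and proper submodules of $S$ receive no nonzero map from $S$, so Lemma~\ref{lattices}(1) gives the stated values.

For hom otopy invariance we use $(*)$, together with (1) over the field $K$. Modules induced from $R_K$ have forms induced from $R_\cO$ by Lemma~\ref{forms}(1), and their fibres have the same value in $N_0=\bV(R)$. By symmetry, it remains to treat $H_X$ for an f.g.\ right ideal $X$ of $R_K$ containing $a$.

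By Lemma~\ref{forms}(2), $X$ has a form $E$ with $a\in E\subseteq R_\cO$. The cokernel of the split injection $eR'_\cO\to E\otimes_{R_\cO} R'_\cO$ is a form of $H_X$. For $i=0,1$, let $X_i\in\mathcal X$ and $W_i$ be the image and kernel of $E_i\to R$. The fibre of our form at $i$ is $H_{X_i}\oplus(W_i\otimes R')$, which has value $h_{X_i}+[W_i]$. For $Z\in\mathcal Z$,
\[h_{X_i}+[W_i]+g_Z=[\ker(E_i\to R/Z)].\]
These two kernels are the fibres of the kernel of the surjection $E\to(R/Z)_\cO$, which is f.g.\ projective. So they are equal in $\bV(R)$, and Lemma~\ref{envelope}(2) gives $h_{X_0}+[W_0]=h_{X_1}+[W_1]$.

(3) For $X\in\mathcal X$, write $X/aR=X'/aR\oplus W$ with $X'/aR$ bound and $W$ projective. Then $X\cong X'\oplus W$ and $H_X\cong H_{X'}\oplus(W\otimes R')$. By Proposition~\ref{finite}, only finitely many $X'$ occur, and the same argument applies to $\mathcal Z$. Thus $\V(R')$ is f.g., and so is its image $N$. A finite subset of the given generators then generates $N$, so $N$ is standard.
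\end{proof}

We can now prove the realization theorem.

\begin{thm}\label{main}
Let $M$ be a nonzero countable conical monoid with graded refinement and order-unit $u$, and let $k$ be a finite field. There is a countable semiprimitive exchange $k$-algebra $R$ with
\[(\V(R),[R])\cong(M,u).\]
If $M$ is simple, then so is $R$.
\end{thm}
\begin{proof}
Consider pairs $(A,\delta)$, where $A$ is elementary and $\delta:\V(A)\to M$ is homotopy invariant with $\delta[A]=u$. There is such a pair with $A=k$. By Bergman's theorems and Proposition~\ref{key}(3), $\V(A)$ is always f.g. We can extend a pair in three ways.

(I) Suppose $P\ne0$ and $\delta[P]=x+y$. Take the extension $A'$ of type (I), and send the two new generators to $x$ and $y$.

(II) Suppose $P,Q\ne0$ and $\delta[P]=\delta[Q]$. Take the extension $A'$ of type (II); then $\delta$ factors through $\V(A')$.

In these two cases Bergman's theorems over $K$ show that $\V(A'_K)$ is generated by modules induced from $A_K$ or from $A'$. So the new homomorphism is homotopy invariant by $(*)$.

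(III) Suppose $f\in A$ is not idempotent. Take the extension $A'$ of type (III) with $a=f$ and $b=1-f$. The map $\delta$ is defined on $N_0=\bV(A)$, and $N$ is standard. By graded refinement it extends to $N$. Compose this extension with $\omega:\V(A')\to N$.

Each pair presents countably many such tasks. By a diagonal enumeration we obtain a sequence of extensions $(A_n,\delta_n)$ in which each task is carried out at a later stage, unless by then the element has become idempotent or one of the modules has become zero. By (III), $A_\infty=\varinjlim A_n$ is an exchange ring. Let $\delta:\V(A_\infty)\to M$ be the limit map. It is onto by (I), since $u$ is an order-unit. By (II), $\delta[P]=\delta[Q]\neq0$ implies $P\cong Q$.

Let $I$ be the ideal generated by the entries of all idempotent matrices whose classes lie in $\delta^{-1}(0)$. A module with class in $\V(I)$ is a summand of a finite sum of modules with classes in $\delta^{-1}(0)$. Since $M$ is conical, $\V(I)=\delta^{-1}(0)$. By \eqref{quot}, $\V(A_\infty/I)\cong M$. Let $R$ be the quotient of $A_\infty/I$ by its Jacobson radical. There are no nonzero idempotent matrices over the radical, so \eqref{quot} gives $\V(R)\cong M$. Finally, each nonzero ideal of $R$ contains a nonzero idempotent. If $M$ is simple, that idempotent generates $R$ as an ideal.
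\end{proof}

\section{Applications}
In this section we apply Theorem~\ref{main} to monoids of intervals (Theorem~\ref{intervals}) and to algebraically closed and generic monoids (Theorem~\ref{generic}).

We first spell out what must be checked. Let $N$ be standard, with generators $h_i$ of degree $1$ and $g_j$ of degree $-1$. Let $\phi:N_0\to M$ be a homomorphism, and put $p_{ij}=\phi(h_i+g_j)$. This family satisfies \eqref{array}. Each element of $N$ is the sum of an element of $N_0$ and either some $h$'s or some $g$'s. Hence elements $H_i,G_j\in M$ define an extension of $\phi$ precisely when the following hold:
\begin{itemize}
\item[(E1)] $H_i+G_j=p_{ij}$ for all $i,j$;
\item[(E2)] each relation $c+\sum_{r=1}^nh_{i_r}=c'+\sum_{r=1}^nh_{l_r}$ with $c,c'\in N_0$ gives $\phi(c)+\sum H_{i_r}=\phi(c')+\sum H_{l_r}$, and likewise for the $g$'s.
\end{itemize}

\subsection{Monoids of intervals}
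A \emph{Riesz group} is a directed partially ordered abelian group $G$ with the interpolation property. Its positive cone $G^+$ has graded refinement. Indeed, choose $\gamma$ with $p_{11}-p_{1j}\le\gamma\le p_{i1}$ for all $i,j$, and put $H_i=p_{i1}-\gamma$ and $G_j=p_{1j}-p_{11}+\gamma$. Then (E1) holds, and (E2) follows by cancellation.

An \emph{interval} is a nonempty, upward directed, lower subset of $G^+$. Under elementwise addition the intervals form a conical monoid $\Int(G)$ with order-unit $G^+$; see \cite{good} and \cite{wehint}. This monoid is usually uncountable. For countable $G$, fix an enumeration of $G$ and a set $\Omega\subseteq\mathbb{N}$ from which addition and order are computable. The intervals that are recursively enumerable relative to $\Omega$ form a countable submonoid $\Int_\Omega(G)$. Every countable set of intervals lies in such a submonoid.

\begin{thm}\label{intervals}
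For any nonzero countable Riesz group $G$, the monoids $\Int(G)$ and $\Int_\Omega(G)$ have graded refinement. Hence $\Int_\Omega(G)\cong\V(R)$ for a semiprimitive exchange ring $R$.
\end{thm}
\begin{proof}
By interpolation, the intersection of two intervals is an interval, and
\begin{equation}\label{distr}
(I\cap I')+J=(I+J)\cap(I'+J).
\end{equation}
For if $x$ lies on the right, there are $z\in J$, $y\in I$ and $y'\in I'$ with $0,x-z\le y,y'$, and we interpolate. For $y\in I$, the set $I-y=\{x\ge0\mid x+y\in I\}$ is an interval. If $y_r\in I_r$ and $s\ge0$, then $s+\sum y_r\in\sum I_r$ implies $s\in\sum(I_r-y_r)$.

Call a family $(x_i,y_j)$ in $G^+$ \emph{admissible} if $x_i+y_j\in p_{ij}$ for all $i,j$. The zero family is admissible. For an admissible family put
\[A_i=\bigcap_j(p_{ij}-y_j)\ni x_i,\qquad B_j=\bigcap_i(p_{ij}-x_i)\ni y_j.\]
We describe two ways of increasing it.

First, let $s\in p_{ij}$. After increasing $s$ we may assume that $s\ge x_i+y_j$. For all $i',j'$,
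\[s+x_{i'}+y_{j'}\in p_{ij}+p_{i'j'}=p_{ij'}+p_{i'j}.\]
So $s\in A_i+B_j$ by \eqref{distr}. Choose $x\in A_i$ and $y\in B_j$ with $x\ge x_i$, $y\ge y_j$ and $s\le x+y$. By Riesz decomposition, $s=x'+y'$ with $x_i\le x'\le x$ and $y_j\le y'\le y$. Replacing $x_i,y_j$ by $x',y'$ gives an admissible family.

Second, take a relation as in (E2), let $z\in\phi(c)$, and put $s=z+\sum x_{i_r}$. For any $j_1,\dots,j_n$, adding $\sum g_{j_r}$ to the relation gives
\[s+\sum y_{j_r}\in\phi(c)+\sum p_{i_rj_r}=\phi(c')+\sum p_{l_rj_r}.\]
By \eqref{distr}, $s\in\phi(c')+\sum A_{l_r}$. We can therefore increase each $x_l$ within $A_l$ so that $s\le z'+\sum x_{l_r}$ for some $z'\in\phi(c')$. The new family is admissible. Relations among the $g$'s are treated in the same way.

There are countably many such tasks. Perform each infinitely often, and let $H_i$ and $G_j$ be the intervals generated by the successive values of $x_i$ and $y_j$. Admissibility and the first kind of task give (E1). The second kind, applied to each relation in both directions, gives (E2).

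If $\phi$ takes values in $\Int_\Omega(G)$, the tasks can be enumerated relative to $\Omega$, since $N$ is finitely presented. Each step asks for finitely many elements satisfying conditions that are enumerable relative to $\Omega$, so it can be done by search. Hence $H_i,G_j\in\Int_\Omega(G)$. The last assertion follows from Theorem~\ref{main}.
\end{proof}

\begin{exas}
Ortega and Pardo \cite{op} constructed simple Riesz groups $G\subseteq\mathbb{Q}$ with an interval $D$ and an integer $q\ge2$ such that $(q-1)D\ne G^+=qD$. Choose $\Omega$ so that $D\in\Int_\Omega(G)$. Then $x=(q-1)D$ and $y=G^+$ are distinct, while $2x=x+y=2y$. So the monoid realized in Theorem~\ref{intervals} is not separative.
\end{exas}

\subsection{Algebraically closed and generic monoids}
Let $\mathcal C$ be the class of nonzero conical monoids with a distinguished order-unit. Let $\mathcal C_\infty$ be the subclass of simple monoids having an element $\infty$ with $x+\infty=\infty$ for all $x$. Embeddings are required to preserve the order-unit, and also $\infty$ in the second class. A member $M$ of either class is \emph{algebraically closed} in that class if every finite system of equations over $M$ which is solvable in an extension within the class is solvable in $M$. Wehrung \cite{weh} studied monoids of this kind in connection with embeddings into refinement monoids.

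\begin{lem}\label{extend}
Let $M$ belong to $\mathcal C$ or to $\mathcal C_\infty$, let $N$ be standard, and let $\phi:N_0\to M$ be a homomorphism. Then $\phi$ extends to a homomorphism from $N$ to an extension $M'$ of $M$ in the same class. If $M$ is countable, so is $M'$.
\end{lem}
\begin{proof}
Suppose that some $p_{ij}$ is zero, say $p_{11}=0$. Then $H_i=p_{i1}$ and $G_j=p_{1j}$ satisfy (E1) and (E2) in $M$ itself.

Otherwise consider $M\langle p\rangle$. Its generators satisfy (E1) and (E2) by Lemma~\ref{envelope}. A sum of generators has degree zero only if its $h$'s and $g$'s pair off into nonzero elements of $M$. So $M\langle p\rangle$ is conical. It has the same order-unit, since $h_i,g_j\le p_{ij}$. This settles the class $\mathcal C$.

For $\mathcal C_\infty$, choose $n$ such that every sum of $n$ of the $p_{ij}$, with repetitions allowed, equals $\infty$. Let $J$ be the set of elements of $M\langle p\rangle$ lying above $\infty$, above a sum of $n$ $h$'s, or above a sum of $n$ $g$'s. Then $J\cap M=\{\infty\}$, and each nonzero element has a multiple in $J$. Collapsing $J$ to one point gives the required $M'$.
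\end{proof}

We topologize the countably infinite members of either class in the usual way. Take $\mathbb{N}$ as the underlying set, and regard the addition table and the distinguished elements as a point of a countable power of $\mathbb{N}$. Each class is then a $G_\delta$ set, hence a Polish space, and so is its subspace of refinement monoids.

\begin{thm}\label{generic}
$(1)$ Every countable algebraically closed member of $\mathcal C$ is isomorphic to $\V(R)$ for a semiprimitive exchange ring $R$. The same holds for $\mathcal C_\infty$, with $R$ simple.

$(2)$ In the space of countably infinite refinement monoids in $\mathcal C$, those realized by exchange rings contain a dense $G_\delta$ set. The same holds for $\mathcal C_\infty$ and simple exchange rings.
\end{thm}
\begin{proof}
(1) By R\'edei's theorem, extending $\phi:N_0\to M$ amounts to solving a finite system of equations over $M$. So algebraically closed monoids have graded refinement by Lemma~\ref{extend}, and Theorem~\ref{main} applies.

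(2) There are countably many standard monoids $N$, and for each of them both $N$ and $N_0$ are finitely presented. Hence graded refinement is a $G_\delta$ condition. By applying Lemma~\ref{extend} countably many times, we embed any countable member of the class in a countable member with graded refinement. The larger monoid can be enumerated so as to retain any given finite part of the original table. So the monoids with graded refinement are dense. They are refinement monoids, and Theorem~\ref{main} realizes them.
\end{proof}

We end by showing that graded refinement is not necessary for realization.

\begin{exas}\label{limit}
Let $M=\langle p,q,z\mid p=p+z,\ q=q+z\rangle$. This is a graph monoid, so it is realized by a regular ring \cite{ab}. It is also the degree zero part of $N=\langle z,h,g_1,g_2\mid h=h+z\rangle$, with degrees $0,1,-1,-1$, where $p=h+g_1$ and $q=h+g_2$. An extension of the identity of $M$ would send $h$ to an element which lies below both $p$ and $q$ and absorbs $z$. The only elements below both are the multiples of $z$, and none of them absorbs $z$. Thus $M$ does not have graded refinement. Whether every countable conical refinement monoid is realized by an exchange ring remains open.
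\end{exas}

\begin{thebibliography}{99}

\bibitem{ara} P. Ara, The realization problem for von Neumann regular rings, in \emph{Ring Theory 2007}, World Scientific, 2009; arXiv:0802.1872.

\bibitem{abcpv} P. Ara, J. Bosa, L. Cantier, E. Pardo and E. Vilalta, Super adaptable graphs and the realization problem, arXiv:2609.21420.

\bibitem{abp} P. Ara, J. Bosa and E. Pardo, The realization problem for finitely generated refinement monoids, \emph{Selecta Math.} \textbf{26} (2020), Paper 33.

\bibitem{ab} P. Ara and M. Brustenga, The regular algebra of a quiver, \emph{J. Algebra} \textbf{309} (2007), 207--235.

\bibitem{ag} P. Ara and K. R. Goodearl, The realization problem for some wild monoids and the Atiyah problem, \emph{Trans. Amer. Math. Soc.} \textbf{369} (2017), 5665--5710.

\bibitem{levels} P. Ara, K. R. Goodearl, P. P. Nielsen, K. C. O'Meara, E. Pardo and F. Perera, Levels of cancellation for monoids and modules, arXiv:2409.06880.

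\bibitem{agop} P. Ara, K. R. Goodearl, K. C. O'Meara and E. Pardo, Separative cancellation for projective modules over exchange rings, \emph{Israel J. Math.} \textbf{105} (1998), 105--137.

\bibitem{amp} P. Ara, M. A. Moreno and E. Pardo, Nonstable $K$-theory for graph algebras, \emph{Algebr. Represent. Theory} \textbf{10} (2007), 157--178.

\bibitem{berg} G. M. Bergman, Coproducts and some universal ring constructions, \emph{Trans. Amer. Math. Soc.} \textbf{200} (1974), 33--88.

\bibitem{cq} J. Cuntz and D. Quillen, Algebra extensions and nonsingularity, \emph{J. Amer. Math. Soc.} \textbf{8} (1995), 251--289.

\bibitem{good} K. R. Goodearl, $K_0$ of multiplier algebras of $C^*$-algebras with real rank zero, \emph{$K$-Theory} \textbf{10} (1996), 419--489.

\bibitem{hn} R. Hazrat and T. G. Nam, Realizing ultragraph Leavitt path algebras as Steinberg algebras, arXiv preprint, 2020.

\bibitem{nich} W. K. Nicholson, Lifting idempotents and exchange rings, \emph{Trans. Amer. Math. Soc.} \textbf{229} (1977), 269--278.

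\bibitem{op} E. Ortega and E. Pardo, Simple Riesz groups of rank one having wild intervals, \emph{J. Algebra} \textbf{284} (2005), 111--140.

\bibitem{sch} A. Schofield, Universal localisations of hereditary rings, arXiv:0708.0257.

\bibitem{wehint} F. Wehrung, Monoids of intervals of ordered abelian groups, \emph{J. Algebra} \textbf{182} (1996), 287--328.

\bibitem{weh} F. Wehrung, Embedding simple commutative monoids into simple refinement monoids, \emph{Semigroup Forum} \textbf{56} (1998), 104--129.

\end{thebibliography}
\end{document}
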